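# Log-Concave Rearrangement and Brunn–Minkowski Inequalities in a Convex Set

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

This paper concerns rearrangements that respect a convex constraint. Let $\Omega\subset\mathbb R^n$ be a bounded convex open set and let $u\ge0$ vanish outside $\Omega$. We ask whether $u$ can be replaced by a function with convex level sets, again vanishing outside $\Omega$, without raising its energy or the lower order terms that accompany the energy in a variational problem. Schwarz symmetrization does this only when $\Omega$ is a ball.

Stredulinsky and Ziemer [SZ] constructed an equimeasurable rearrangement of this kind for the total variation, when $n=2$ or $\Omega$ satisfies a great circle condition. For $\int|\nabla u|^p$ with $p>1$, results of Laurence and Stredulinsky [LS] rule out an equimeasurable rearrangement. We show that for $p=2$ the obstruction disappears, for every convex set and in every dimension, once equimeasurability is replaced by a convex ordering.

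To be precise, suppose $\int u^2=1$, and let $\mu_u$ be the probability measure $e^{-y}\,dx\,dy$ on the set $\{e^{-y}<u(x)^2\}\subset\mathbb R^{n+1}$. We find a log-concave function $\tilde u$ such that
$$
\int(e\cdot\nabla\tilde u)^2\le\int(e\cdot\nabla u)^2,\qquad \int g\,d\mu_{\tilde u}\le\int g\,d\mu_u \tag{1.1}
$$
for **every** direction $e$ and **every** convex function $g$ on $\mathbb R^{n+1}$. The Dirichlet integral decreases strictly unless $u$ is already log-concave. The function $\tilde u$ stays in every convex set that supports $u$, and has the same $L^2$ norm and entropy as $u$. No $L^r$ norm increases, nor does the measure of the support, nor does $\int Vu^2$ for any convex $V$.

Our main result, Theorem 4.1, does the same for two functions at once, and so joins a Pólya–Szegő principle to a Brunn–Minkowski inequality. It also contains the corresponding statement for perimeter, Theorem 4.4. Let $I(\Omega,v)$ be the least perimeter of a subset of $\Omega$ of volume $v$, the quantity studied in [SZ]. We obtain
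$$
\frac{I(s_0\Omega_0+s_1\Omega_1,\;v_0^{s_0}v_1^{s_1})}{v_0^{s_0}v_1^{s_1}}\le s_0\frac{I(\Omega_0,v_0)}{v_0}+s_1\frac{I(\Omega_1,v_1)}{v_1} \tag{1.2}
$$
for bounded convex $\Omega_0,\Omega_1$, volumes $0<v_i\le|\Omega_i|$, and positive weights with $s_0+s_1=1$. Dembo, Cover and Thomas [DCT] asked whether the ratio of volume to perimeter is concave under Minkowski addition, and this is false for $n\ge3$ [FGM]. Inequality (1.2) says that the expected bound on perimeter over volume does hold for a subset of the Minkowski sum, of volume equal to the geometric mean. There is a similar inequality for the first Dirichlet eigenvalue, Corollary 4.3, which strengthens that of Brascamp and Lieb [BL].

The convexity theorems in the literature treat one variational problem at a time. In a general convex set, perimeter minimizers are known to be convex for volumes at least that of the Cheeger set [ACC], [AC]. With a convex potential in place of $\Omega$, a question attributed to Almgren, convexity is known in the plane [M3], [DG], for small volume [FM], and for large volume [BDG]. The analogous question for the first eigenvalue is raised in [H, §3.4]. Here a single convex competitor serves for all volumes, containers and potentials simultaneously, in the sense that it depends only on the set or function being replaced.

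In Section 3 we find a log-concave solution $u$ of the Euler–Lagrange equation of a regularized problem. We extend $-2\log u$ to one more variable as an envelope of round paraboloids. The extension gives a vector field which, composed with a monotone transport map, bounds the energy of an arbitrary competitor from below. In Section 4 a minimax argument handles all lower order terms together. The envelope computation descends from [ALL], and the extension is a parabolic counterpart of the dome of hyperbolic geometry [EM]. The use of transport follows Gromov's proof of the isoperimetric inequality, as developed in [C] and [CNV].

The method depends on the energy being quadratic. We obtain nothing for $p\ne1,2$ or for general anisotropic perimeters, and we do not determine the cases of equality in Theorem 4.4.

## 2. Notation and Preliminaries.

We put $N=n+1$ and write points of $\mathbb R^N$ as $X=(x,y)$. Lebesgue measure and perimeter are denoted by $|E|$ and $P(E)$, and $T_\#\mu$ is the image of $\mu$ under $T$. Positive constants $c,C$ may change from line to line.

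A function $v\in H^1(\mathbb R^n)$ is *admissible* if $v\ge0$, $\int v^2=1$ and $\int|x|^4v^2<\infty$. For such $v$ let
$$
K_v=\{(x,y):e^{-y}<v(x)^2\},\qquad d\mu_v=e^{-y}\chi_{K_v}\,dX,\qquad \mathcal D(v)=\int\nabla v\otimes\nabla v\,dx .
$$
Then $\mu_v$ is a probability measure with first marginal $v^2dx$, and $v$ is log-concave exactly when $K_v$ is convex. Integration in $y$ gives
$$
\int y\,d\mu_v=1-\int v^2\log v^2,\qquad \int e^{(1-r/2)y}\,d\mu_v=\frac2r\int v^r\quad(r>0). \tag{2.1}
$$

For probability measures with finite first moments we write $\mu\preceq\mu'$ if $\int g\,d\mu\le\int g\,d\mu'$ for every lower semicontinuous convex $g:\mathbb R^N\to(-\infty,\infty]$. By approximation it is enough to test with the countable family
$$
g=\max(0,\ell_1,\dots,\ell_k),\qquad \ell_j\ \text{affine with rational coefficients.} \tag{2.2}
$$

**2.1 Lemma.** *Let $v_j$ be admissible with $\int|\nabla v_j|^2+|x|^4v_j^2$ bounded. A subsequence converges in $L^2$, almost everywhere, and weakly in $H^1$ to an admissible $v$. Along it, $\mu_{v_j}\to\mu_v$ in total variation, with bounded second moments. In particular $\int g\,d\mu_{v_j}\to\int g\,d\mu_v$ for Lipschitz $g$.*

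**Proof.** The first assertion follows from Rellich's theorem. The total variation of $\mu_{v_j}-\mu_v$ is $\|v_j^2-v^2\|_{1}$. The Sobolev inequality and (2.1), with $r$ slightly greater than 2, bound $\int y_-^2\,d\mu_{v_j}$. Finally,
$$
\int y_+^2\,d\mu_{v_j}\le4\int|x|^2v_j^2+\int_{\{y>2|x|\}}y^2e^{-y}\,dX.\qquad\blacksquare
$$

The Hessian of a convex function is understood in the almost everywhere sense of Alexandrov. It is the almost everywhere limit of the Hessians of the mollified functions. We will need the following results of McCann [M1], [M2].

**2.2 Theorem.** *Let $\mu$ and $\nu$ be probability measures on $\mathbb R^N$ with densities $f$ and $f_1$. There is a lower semicontinuous convex $\varphi$ with $(\nabla\varphi)_\#\mu=\nu$. Its Legendre transform $\varphi^*$ satisfies $(\nabla\varphi^*)_\#\nu=\mu$, and the two gradients are inverse to each other almost everywhere. At $\mu$-almost every point $D^2\varphi$ is positive definite, and*
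$$
D^2\varphi^*(\nabla\varphi)=(D^2\varphi)^{-1},\qquad f=f_1(\nabla\varphi)\det D^2\varphi .
$$

## 3. Main Results.

Throughout this section $g(x,y)=V(x)+g_0(x,y)$, where for some $\varepsilon>0$
$$
\begin{cases}
V\ge0,\quad V-\varepsilon|x|^2\ \text{is convex},\quad c|x|^4-C\le V\le C(1+|x|)^4,\\
g_0\ge0\ \text{is convex and Lipschitz on }\mathbb R^N.
\end{cases}\tag{3.1}
$$
We consider, on admissible functions, the energy
$$
\mathcal E(v)=2\int|\nabla v|^2\,dx+\int g\,d\mu_v .
$$
For $u=e^{-w/2}$ its Euler–Lagrange equation is
$$
\Delta w-\tfrac12|\nabla w|^2+g(x,w)=\kappa, \tag{3.2}
$$
with $\kappa$ constant. We begin by finding a convex solution.

**3.1 Lemma.** *There are $\kappa\in\mathbb R$, $k_0>0$ and a solution $w\in C^2(\mathbb R^n)$ of (3.2) such that*
$$
\int e^{-w}=1,\qquad D^2w\ge k_0I,\qquad c|x|^3-C\le w\le C(1+|x|)^3 .
$$

**Proof.** Fix $\beta>\operatorname{Lip}g_0$. Suppose that $F$ is bounded below, $F\le C(1+|x|)^4$, and $F-\varepsilon|x|^2$ is convex. We first solve
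$$
\beta w=\Delta w-\tfrac12|\nabla w|^2+F. \tag{3.3}
$$
Let $W_s$ be a Brownian motion, and for $L>0$ put
$$
w_L(x)=\inf_{|\alpha|\le L}\mathbb E\int_0^\infty e^{-\beta s}\big(\tfrac12|\alpha_s|^2+F(x_s)\big)\,ds,\qquad x_s=x+\int_0^s\alpha+\sqrt2\,W_s,
$$
the infimum being over progressively measurable controls. By the standard theory of controlled diffusions [FS], $w_L$ is a classical solution of (3.3) with $\frac12|p|^2$ replaced by $\sup_{|\alpha|\le L}(\alpha\cdot p-\frac12|\alpha|^2)$. Also $\min F/\beta\le w_L\le C(1+|x|)^4$, uniformly in $L$.

Take two initial points and two controls, and let $2d_s$ be the difference of the trajectories. Averaging the controls lowers the mean of the two costs by at least
$$
\mathbb E\int_0^\infty e^{-\beta s}\big(\tfrac12|\dot d_s|^2+\varepsilon|d_s|^2\big)\,ds\ge\tfrac12k_0|d_0|^2,
$$
where $k_0>0$ depends only on $\beta$ and $\varepsilon$. Hence $D^2w_L\ge k_0I$. The $w_L$ are therefore locally uniformly Lipschitz, and by elliptic estimates they converge as $L\to\infty$ to a $C^2$ solution of (3.3).

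This solution is unique among uniformly convex solutions of polynomial growth. Indeed, subtract the equations for $w_1$ and $w_2$, multiply by $(w_1-w_2)e^{-(w_1+w_2)/2}$, and integrate.

For large $M$, let $\mathcal C$ be the set of $\psi$ such that $\psi(0)=0$, $\psi-\frac12k_0|x|^2$ is convex, and
$$
\psi(x)-\psi(x')\le M(1+|x|)^3\quad\text{for all }x,x' .
$$
This set is convex, and compact for locally uniform convergence. Given $\psi\in\mathcal C$, put $w_0=\psi+\log\int e^{-\psi}$ and $F=g(x,w_0)+\beta w_0$. Since $g_0+\beta y$ is convex and increasing in $y$, the function $F-\varepsilon|x|^2$ is convex. Moreover,
$$
F(x)-F(x')\le CM(1+|x|)^4-c|x'|^4,
$$
with constants independent of $M$.

Let $w$ solve (3.3) and let $x_*$ be its minimum point. Then $\beta w\ge\beta w(x_*)\ge F(x_*)$, so
$$
\tfrac12|\nabla w|^2+c|x_*|^4\le\Delta w+CM(1+|x|)^4 .
$$
Multiply by the square of a cutoff function for $B_{2R}$, $R\ge1$, and integrate by parts. It follows that $|x_*|^4\le CM$, and that the mean of $|\nabla w|^2$ over $B_{2R}$ is at most $CMR^4$. By convexity $|\nabla w|\le C\sqrt M(1+|x|)^2$. Thus
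$$
w(x)-w(x_*)\le\nabla w(x)\cdot(x-x_*)\le CM^{3/4}(1+|x|)^3 .
$$
For large $M$ the map $\psi\mapsto w-w(0)$ therefore sends $\mathcal C$ into itself. It is continuous by the uniqueness just proved, so it has a fixed point by the Schauder–Tychonoff theorem. The corresponding $w_0$ solves (3.2), and we now call it $w$.

It remains to prove the lower bound. Since $\Delta w\geq0$, we have $|\nabla w|^2\ge2(V-\kappa)$. Now
$$
|\nabla w|\ge a|x|^2\ \text{ for }|x|\ge\rho\quad\Longrightarrow\quad w\ge\min w+\tfrac a3(|x|-\rho)_+^3 . \tag{3.4}
$$
To see this, note that the hypothesis gives $|\nabla w^*(p)|\le\rho+(|p|/a)^{1/2}$. Integrate this and take Legendre transforms. ∎

Fix this $w$, and write $u=e^{-w/2}$, $K=K_u$ and $\mu=\mu_u$. For $z=(x,t)\in\mathbb R^n\times\mathbb R$ define
$$
\hat w(z)=\inf\Big\{\sum\lambda_jw(x_j):\ \sum\lambda_jx_j=x,\ \ \sum\lambda_j|x_j-x|^2=t^2\Big\}, \tag{3.5}
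$$
the infimum being over finite convex combinations. The next lemma is the key to the paper.

**3.2 Lemma.** *The function $\hat w-\frac12k_0|z|^2$ is convex, and $\hat w(x,0)=w(x)$. On $\{t\ge0\}$ the gradient of $\hat w$ is locally Lipschitz, and $\hat w,\nabla\hat w,D^2\hat w$ have polynomial growth. For $t>0$ put*
$$
k=\hat w_t/t,\qquad b=\Delta\hat w-\tfrac12|\nabla\hat w|^2+g(x,\hat w)-\kappa .
$$
*Then $k\ge k_0$, and almost everywhere*
$$
D^2\hat w\ge kI,\qquad b\le k. \tag{3.6}
$$

**Proof.** For any unit vector $e$,
$$
w(x)\le\hat w(x,t)\le\tfrac12\big(w(x+te)+w(x-te)\big).
$$
Let $\Gamma(z)=(1,x,|z|^2)\in\mathbb R^{n+2}$. The constraints in (3.5) say that $\sum\lambda_j\Gamma(z_j)=\Gamma(z)$, where $z_j=(x_j,0)$. Thus $\hat w$, as a function of $\Gamma(z)$, is the convex envelope of $w$ placed on the paraboloid $\Gamma(\mathbb R^n\times\{0\})$. In particular $\hat w$ is continuous. The infimum is attained, because $w(x)/|x|^2\to\infty$.

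Fix $z_0=(x_0,t_0)$ with $t_0\ne0$, and an optimal combination with all $\lambda_j>0$. Since $\Gamma(z_0)$ is in the relative interior of the domain of the envelope, there is a supporting function
$$
q(z)=\tfrac k2|z|^2+a\cdot x+a_0,\qquad q\le\hat w,\qquad q(z_0)=\hat w(z_0).
$$
Necessarily $w(x_j)=q(z_j)$ for every $j$. Hence
$$
\nabla w(x_j)=kx_j+a,\qquad B_j:=D^2w(x_j)-kI\ge0 .
$$
At least two of the $x_j$ are distinct, so $k\ge k_0$. As $\hat w$ is the supremum of such functions $q$, the first assertion follows.

We next bound $\hat w-q$ from above. Consider the functions $\omega(z)=\alpha|z|^2+\gamma\cdot x+\gamma_0$ which vanish at every $z_j$. They also vanish at $z_0$. At any zero of $\omega$,
$$
|\nabla\omega|^2=|\gamma|^2-4\alpha\gamma_0 .
$$
Therefore $\nabla\omega(z_0)\mapsto\nabla\omega(z_j)$ is a well defined isometry from a subspace of $\mathbb R^{n+1}$ into $\mathbb R^n\times\{0\}=\mathbb R^n$. Extend it by zero on the orthogonal complement, and call it $R_j$. Then $R_jR_j^T\le I$, and
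$$
\nabla\omega(z_j)\cdot R_jh=\nabla\omega(z_0)\cdot h\qquad\text{for all }h\in\mathbb R^{n+1}.
$$
Consequently every linear functional that annihilates all the $\Gamma(z_j)$ also annihilates
$$
D\Gamma(z_0)h-\sum\lambda_jD\Gamma(z_j)R_jh .
$$
This vector thus equals $\sum l_j(h)\Gamma(z_j)$ for some linear forms $l_j$, and its first component shows that $\sum l_j=0$. Since $t_0\ne0$, for small $h$ we can write
$$
\sum\big(\lambda_j+l_j(h)\big)\,\Gamma(z_j+R_jh)=\Gamma\big(z_0+\Theta(h)\big),
$$
where $\Theta$ is smooth and $\Theta(h)=h+O(|h|^2)$. Use this combination in (3.5), subtract $q$, which is linear in $\Gamma$, and invert $\Theta$. We obtain
$$
0\le(\hat w-q)(z_0+h)\le\tfrac12\sum\lambda_jB_jR_jh\cdot R_jh+o(|h|^2). \tag{3.7}
$$
In particular $\nabla\hat w(z_0)=\nabla q(z_0)$, and so $k=\hat w_t/t$ at $z_0$.

The trace of $\sum\lambda_jR_j^TB_jR_j$ is at most $\sum\lambda_j\operatorname{tr}B_j$. Also
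$$
\sum\lambda_j|kx_j+a|^2=|kx_0+a|^2+k^2t_0^2=|\nabla\hat w(z_0)|^2 .
$$
By (3.2) at the points $x_j$ and the convexity of $g$,
$$
0\le\sum\lambda_j\operatorname{tr}B_j\le\tfrac12|\nabla\hat w(z_0)|^2-g\big(x_0,\hat w(z_0)\big)+\kappa-nk. \tag{3.8}
$$

Since $\hat w$ is convex and of cubic growth, (3.8) bounds both $k$ and $\sum\lambda_j\operatorname{tr}B_j$ by $C(1+|z_0|)^4$. A convex function with the upper expansion (3.7) at every point, and with locally bounded coefficients, has a locally Lipschitz gradient. The bounds are uniform up to $t=0$. Finally, at a point of twice differentiability, (3.7) gives
$$
D^2\hat w\ge kI,\qquad \Delta\hat w\le(n+1)k+\sum\lambda_j\operatorname{tr}B_j .
$$
Together with (3.8), this is (3.6). ∎

We now transfer this information to $K$. The map $\iota(z)=(x,\hat w(z))$ is a locally bi-Lipschitz bijection from $\{t>0\}$ onto $K$, and in these coordinates $d\mu=\hat w_te^{-\hat w}dz$. Define $\phi$ on $K$ by $\phi(\iota(z))=-t$. It is convex, and
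$$
\nabla\phi=(\nabla_x\hat w,-1)/\hat w_t .
$$
By Lemma 3.2, $\nabla\phi$ is a locally bi-Lipschitz bijection from $K$ onto $\mathbb H=\{(p,-\sigma):p\in\mathbb R^n,\ \sigma>0\}$. Hence $\nu=(\nabla\phi)_\#\mu$ has a positive density on $\mathbb H$.

On $\mathbb H$ consider the convex function $f(p,-\sigma)=(1+|p|^2)/(2\sigma)$. Its gradient has the form
$$
\nabla f=\Big(\zeta,\ \tfrac12|\zeta|^2+\frac1{2\sigma^2}\Big),\qquad\zeta=p/\sigma. \tag{3.9}
$$
Let $Z=\nabla f(\nabla\phi)$, and let $\tau$ be its last component. Then $Z\circ\iota=(\nabla_x\hat w,\frac12|\nabla\hat w|^2)$, and differentiation gives
$$
DZ=D^2f\,D^2\phi=D\iota\;D^2\hat w\;(D\iota)^{-1}. \tag{3.10}
$$
Regarding $k$ and $b$ as functions on $K$, we see that the eigenvalues of $DZ$ are at least $k$, and that
$$
b=\operatorname{div}Z-\tau+g-\kappa\le k. \tag{3.11}
$$

**3.3 Theorem.** *Let $v\in C^1_c(\mathbb R^n)$ be admissible, and let $\varphi$ be a convex function with $(\nabla\varphi)_\#\mu_v=\nu$. Put*
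$$
S=\nabla\varphi^*\circ\nabla\phi,\qquad \sigma_v(x)=\sup\{-\partial_y\varphi(x,y):(x,y)\in K_v\}.
$$
*Then $S_\#\mu=\mu_v$, and*
$$
2\int|\nabla u|^2+\frac12\int_{\{v>0\}}\frac{v^2}{\sigma_v^2}\le2\int|\nabla v|^2+\int\nabla g(X)\cdot\big(S(X)-X\big)\,d\mu. \tag{3.12}
$$

**Proof.** The first assertion follows from Theorem 2.2. Note that $\varphi$ is finite on the open set $K_v$, and $\varphi^*$ is finite on $\mathbb H$. Put
$$
\xi=S-X,\qquad H=D^2\phi,\qquad M=D^2\varphi^*(\nabla\phi)\,H .
$$
The Jacobian equations for $\phi$ and $\varphi$ give
$$
\log\det M=\xi_N\quad\text{almost everywhere.} \tag{3.13}
$$
The matrices $H^{1/2}\,DZ\,H^{-1/2}$ and $H^{1/2}MH^{-1/2}$ are symmetric. The first is at least $kI$, and the second is positive definite.

*The energy of $u$.* On $\{t>0\}$ the field $e^{-\hat w}(\hat w_t\nabla\hat w-\frac12|\nabla\hat w|^2e_t)$ has divergence $\hat w_te^{-\hat w}(\Delta\hat w-\frac12|\nabla\hat w|^2)$. Its outward flux density on $\{t=0\}$ is $\frac12|\nabla w|^2e^{-w}$. Therefore
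$$
2\int|\nabla u|^2=\int(\operatorname{tr}DZ-\tau)\,d\mu. \tag{3.14}
$$

*The energy of $v$.* Let $w_v=-2\log v$ on $\{v>0\}$. Choose smooth monotone functions $\eta_1,\eta_2$ with values in $[0,1]$ as follows: $\eta_1=0$ near $(-\infty,0]$ and $\eta_1=1$ on $[\delta,\infty)$, while $\eta_2=1$ on $(-\infty,L]$, $\eta_2=0$ on $[L+1,\infty)$ and $|\eta_2'|\le2$. Then $\eta=\eta_1(y-w_v(x))\,\eta_2(y)$ has compact support in $K_v$.

Suppose for the moment that $\varphi$ is smooth, with $\sigma=-\partial_y\varphi>0$. Write $Y=\nabla f(\nabla\varphi)=(\zeta,\tau_v)$. Integration by parts gives
$$
\int\eta\,(\operatorname{div}Y-\tau_v)\,d\mu_v=\int\big[\eta_1'\eta_2\,(\zeta\cdot\nabla w_v-\tau_v)-\eta_1\eta_2'\,\tau_v\big]\,d\mu_v .
$$
By (3.9), $\zeta\cdot\nabla w_v-\tau_v\le\frac12|\nabla w_v|^2-1/(2\sigma^2)$. Hence
$$
\int\Big[\eta\operatorname{tr}\big(D^2f(\nabla\varphi)D^2\varphi\big)+\frac{\eta_1'\eta_2}{2\sigma^2}\Big]d\mu_v\le\int(\eta+|\eta_2'|)\,\tau_v\,d\mu_v+2\int|\nabla v|^2 .
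$$

For general $\varphi$, apply this to a mollification of $\varphi-\delta'y$. Remove the mollification, and then let $\delta'\to0$. The integrands on the left are nonnegative, so Fatou's lemma applies. On the right we use bounded and then monotone convergence. Since $\int\tau_v\,d\mu_v=\int\tau\,d\mu<\infty$, we may next let $L\to\infty$ and $\delta\to0$. Using $\sigma\le\sigma_v$ and changing variables by $S$, we obtain
$$
\int\big(\operatorname{tr}(DZ\,M^{-1})-\tau\big)\,d\mu+\frac12\int_{\{v>0\}}\frac{v^2}{\sigma_v^2}\le2\int|\nabla v|^2. \tag{3.15}
$$

*The potential term.* Put $B=DZ-bI$. Let $\xi'$ be a Lipschitz field with compact support in $K$. The identity $\int\operatorname{div}Z\operatorname{div}\xi''=\int\operatorname{tr}(DZ\,D\xi'')$, applied to $\xi''=e^{-y}\xi'$, reads
$$
\int\operatorname{div}Z\,(\operatorname{div}\xi'-\xi'_N)\,d\mu=\int\big(\operatorname{tr}(DZ\,D\xi')-\xi'\cdot\nabla\tau\big)\,d\mu .
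$$
We also have
$$
\int(g-\kappa-\tau)(\operatorname{div}\xi'-\xi'_N)\,d\mu=\int\xi'\cdot(\nabla\tau-\nabla g)\,d\mu .
$$
Adding these and using (3.11),
$$
\int\nabla g\cdot\xi'\,d\mu=\int\big(\operatorname{tr}(B\,D\xi')+b\,\xi'_N\big)\,d\mu .
$$

Now let $\eta\ge0$ be any Lipschitz cutoff with compact support in $K$. Take $\xi'=\eta\xi$, with $\varphi^*$ replaced by a mollification. Since $b\le k$, we have $\operatorname{tr}(BAH)\ge0$ for every symmetric $A\ge0$. Fatou's lemma therefore gives
$$
\int\eta\operatorname{tr}(BM)\,d\mu\le\int\eta\,\big(\operatorname{tr}B-b\,\xi_N+\nabla g\cdot\xi\big)\,d\mu-\int\nabla\eta\cdot B\xi\,d\mu. \tag{3.16}
$$

We show that the last integral can be made to vanish as $\eta\to1$. All moments of $\mu$ and $\mu_v$ are finite, so $\xi\in L^r(\mu)$ for every finite $r$. Since $\hat w_t\ge k_0t$ and $t^{-1/2}e^{-\hat w}$ is integrable, Hölder's inequality shows that also $\xi\in L^r(e^{-\hat w}dz)$ for every finite $r$. Write $\xi=(\xi_x,\xi_N)$ and $\hat B=D^2\hat w-bI\ge0$. By (3.10) the integral in question equals
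$$
\int_{\{t>0\}}\nabla_z\eta\cdot\hat B\,\big(\hat w_t\,\xi_x,\ \xi_N-\nabla_x\hat w\cdot\xi_x\big)\,e^{-\hat w}\,dz .
$$
Take $\eta$ to be the product of a cutoff at $t\sim\delta$ and a cutoff at $|z|\sim R$. The derivative of the second factor contributes a quantity that tends to zero as $R\to\infty$, uniformly in $\delta$, by the polynomial bounds. The derivative of the first contributes at most
$$
\frac{C_R}\delta\int_{U_\delta}(t+\hat B_{tt})\,|\xi|\,dz,\qquad U_\delta=\{0<t<2\delta,\ |z|<2R\}. \tag{3.17}
$$
By the definition of $b$ and by (3.2), locally
$$
0\le\hat B_{tt}=-\Delta_x(\hat w-w)+O(t).
$$
Integrate this against a smooth cutoff in $x$ and use $\hat w-w=O(t^2)$. It follows that $\int_{U_\delta}(t+\hat B_{tt})\le C_R\delta^2$. The integrand is bounded and $\xi\in L^3$, so (3.17) is $O(\delta^{1/3})$.

Letting $\delta\to0$ and then $R\to\infty$ in (3.16), and using (3.13), we conclude that
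$$
\int\nabla g\cdot\xi\,d\mu\ge\int\big(\operatorname{tr}(B(M-I))+b\log\det M\big)\,d\mu. \tag{3.18}
$$

*Conclusion.* By (3.14), (3.15) and (3.18), the right side of (3.12) exceeds the left by at least the $\mu$-integral of
$$
\operatorname{tr}\big(DZ\,(M+M^{-1}-2I)\big)-b\,\big(\operatorname{tr}(M-I)-\log\det M\big).
$$
Let $m_i>0$ be the eigenvalues of $M$. Conjugate by $H^{1/2}$, and use $b\le k$ together with $m-1-\log m\ge0$. The last expression is then at least
$$
k\sum_i\big(m_i^{-1}-1+\log m_i\big)\ge0.\qquad\blacksquare
$$

**3.4 Corollary.** *The log-concave function $u$ is the unique minimizer of $\mathcal E$ among admissible functions.*

**Proof.** By (3.1), $g(S)-g(X)\ge\nabla g\cdot\xi+\varepsilon|\xi_x|^2$. Thus (3.12) gives
$$
\mathcal E(v)\ge\mathcal E(u)+\varepsilon\,W_2(u^2dx,v^2dx)^2
$$
for admissible $v\in C^1_c$, where $W_2$ is the quadratic Wasserstein distance. By truncation, mollification and Lemma 2.1, the inequality extends to all admissible $v$. ∎

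**3.5 Remark.** A linear change of $x$ shifts $y$ by a constant and preserves the class (3.1). Hence everything above remains true with $|\nabla v|^2$ replaced by $Q\nabla v\cdot\nabla v$, for any positive definite matrix $Q$. The equation becomes
$$
\operatorname{tr}(QD^2w)-\tfrac12Q\nabla w\cdot\nabla w+g(x,w)=\kappa,
$$
and the variance in (3.5) is measured with $Q^{-1}$. Integrating the equation against $e^{-w}$ shows that $\kappa\le\min\mathcal E+\operatorname{Lip}g_0$.

## 4. Convex Rearrangement.

Fix $s_0,s_1>0$ with $s_0+s_1=1$. A *coupling* of two probability measures on $\mathbb R^N$ is a measure $\pi$ on $\mathbb R^N\times\mathbb R^N$ having them as marginals. We write $\bar\pi$ for the image of $\pi$ under $(X_0,X_1)\mapsto s_0X_0+s_1X_1$.

**4.1 Theorem.** *Let $u_0$ and $u_1$ be admissible functions with compact support. There are a log-concave admissible function $\tilde u$ and a coupling $\pi$ of $\mu_{u_0}$ and $\mu_{u_1}$ such that*
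$$
\mu_{\tilde u}\preceq\bar\pi,\qquad\mathcal D(\tilde u)\le s_0\mathcal D(u_0)+s_1\mathcal D(u_1), \tag{4.1}
$$
*the second inequality being one between symmetric matrices. Unless $u_0$ and $u_1$ are both log-concave,*
$$
\int|\nabla\tilde u|^2<s_0\int|\nabla u_0|^2+s_1\int|\nabla u_1|^2. \tag{4.2}
$$

**Proof.** Let the open ball $B_R$ contain both supports. Choose admissible $v_{i,m}\in C^1_c(B_R)$ converging to $u_i$ in $H^1$ and almost everywhere as $m\to\infty$. Let $G_1,G_2,\dots$ enumerate the functionals
$$
\int(e\cdot\nabla v)^2\quad(e\in\mathbb Q^n)\qquad\text{and}\qquad\int g\,d\mu_v\quad(g\text{ as in (2.2)}).
$$

*A finite number of constraints.* Fix $m$. With a constant $\Lambda_m\ge m$ to be chosen, put
$$
V_m=\frac{|x|^2}m+\Lambda_m(|x|-R)_+^4,\qquad G_0(v)=2\int|\nabla v|^2+\int V_mv^2 .
$$
For $\theta\in[0,m]^m$ let $\mathcal E_\theta=G_0+\sum_{j\le m}\theta_jG_j$. Section 3 applies to $\mathcal E_\theta$, with a matrix $Q\ge I$. Let $u_\theta=e^{-w_\theta/2}$ be the minimizer.

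The value $\mathcal E_\theta(v_{0,m})$ does not involve $\Lambda_m$. By Remark 3.5, $\kappa$ and $|Q|$ are therefore bounded independently of $\theta$ and $\Lambda_m$. Since $\frac12|Q||\nabla w_\theta|^2\ge V_m-\kappa$, we can fix $\Lambda_m$ so large that $|\nabla w_\theta|\ge|x|^2$ for $|x|\ge2R$ and all $\theta$. By (3.4),
$$
w_\theta\ge\min w_\theta+\tfrac13(|x|-2R)_+^3. \tag{4.3}
$$

Each $G_j(u_\theta)$ is continuous in $\theta$. Indeed, as $\theta'\to\theta$, the functions $u_{\theta'}$ form a minimizing family for $\mathcal E_\theta$. By Lemma 2.1 and uniqueness they converge to $u_\theta$ in $L^2$ and weakly in $H^1$. The terms of $\mathcal E_\theta$ are lower semicontinuous and their sum converges, so the convergence in $H^1$ is strong. It follows that the concave function $\theta\mapsto\min\mathcal E_\theta$ is continuously differentiable, with partial derivatives $G_j(u_\theta)$.

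For a coupling $\pi$ of $\mu_{v_{0,m}}$ and $\mu_{v_{1,m}}$ define target values
$$
\gamma_j(\pi)=s_0G_j(v_{0,m})+s_1G_j(v_{1,m})\qquad\text{or}\qquad\gamma_j(\pi)=\int g\,d\bar\pi,
$$
according as $G_j$ is of the first or the second kind. Put
$$
\gamma_0=2\sum_is_i\int|\nabla v_{i,m}|^2+\frac{R^2}m,\qquad \Psi(\theta,\pi)=\min\mathcal E_\theta-\gamma_0-\sum_{j\le m}\theta_j\gamma_j(\pi).
$$

For given $\theta$, apply Theorem 3.3 to $v_{0,m}$ and $v_{1,m}$, obtaining maps $S_0$ and $S_1$. Average the two inequalities with weights $s_0,s_1$. The potential $g$ of $\mathcal E_\theta$ is convex, so
$$
\nabla g(X)\cdot(s_0S_0+s_1S_1-X)\le g(s_0S_0+s_1S_1)-g(X).
$$
Hence the coupling $\pi_\theta=(S_0,S_1)_\#\mu_{u_\theta}$ satisfies
$$
\Psi(\theta,\pi_\theta)\le-\mathcal R(\theta),\qquad\mathcal R(\theta)=\frac12\sum_is_i\int_{\{v_{i,m}>0\}}\frac{v_{i,m}^2}{\sigma_{v_{i,m}}^2}. \tag{4.4}
$$

The couplings form a weakly compact convex set. The function $\Psi$ is continuous, concave in $\theta$ and affine in $\pi$. By the minimax theorem [S] there is a saddle point $(\theta^m,\pi_m)$, that is,
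$$
\Psi(\theta,\pi_m)\le\Psi(\theta^m,\pi_m)\le\Psi(\theta^m,\pi)\quad\text{for all }\theta,\pi .
$$
Write $\tilde u_m=u_{\theta^m}$, $\mathcal R_m=\mathcal R(\theta^m)$ and $d_j=G_j(\tilde u_m)-\gamma_j(\pi_m)$. The $d_j$ are the partial derivatives of $\Psi(\cdot,\pi_m)$ at its maximum over the cube, so $\theta^m_jd_j=m\,d_j^+$. By (4.4), $\Psi(\theta^m,\pi_m)\le-\mathcal R_m$, which says that
$$
G_0(\tilde u_m)+m\sum_{j\le m}\big(G_j(\tilde u_m)-\gamma_j(\pi_m)\big)_++\mathcal R_m\le\gamma_0. \tag{4.5}
$$

*Passage to the limit.* The right side of (4.5) is bounded as $m\to\infty$. By Lemma 2.1, along a subsequence $\tilde u_m$ converges to a log-concave admissible $\tilde u$, and $\pi_m$ converges weakly to a coupling $\pi$ of $\mu_{u_0}$ and $\mu_{u_1}$. All second moments stay bounded. For fixed $j$, (4.5) gives $G_j(\tilde u_m)\le\gamma_j(\pi_m)+C/m$. In the limit this proves (4.1).

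*The case of equality.* Suppose that (4.2) fails. Then (4.5) shows that $\mathcal R_m\to0$. We deduce that each $u_i$ is log-concave.

Let $w_m,\phi_m,\nu_m$ be the objects of Section 3 associated with $\tilde u_m$. The convex functions $w_m$ converge locally uniformly in the interior of $\{\tilde u>0\}$, and their minima are attained in $B_{2R}$. So they are uniformly bounded below, and (4.3) gives $w_m\ge|x|^2-C$. Since $Q\ge I$, it follows from (3.5) that
$$
\phi_m(x,y)^2\le y+C\quad\text{on }K_{\tilde u_m}.
$$
By convexity, $\nabla\phi_m$ is bounded on each compact subset of the interior of $K_{\tilde u}$, uniformly for large $m$. As $\mu_{\tilde u_m}\to\mu_{\tilde u}$ in total variation, the measures $\nu_m$ are tight on $\mathbb R^N$.

Fix $i$, and let $\varphi_m$ be the convex function used above whose gradient carries $\mu_{v_{i,m}}$ to $\nu_m$. Let $O$ be the interior of the convex hull of the support of $\mu_{u_i}$. We claim that $\nabla\varphi_m$ is locally bounded in $O$, uniformly for large $m$.

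Given $X_*\in O$, choose $\delta>0$ and finitely many balls of positive $\mu_{u_i}$-measure with the following property: if one point is taken from each ball, the convex hull of these points contains $B(X_*,2\delta)$. By tightness, for large $m$ each ball contains a point $X_j$ at which $|\nabla\varphi_m(X_j)|\le C$. Then $\varphi_m$ is finite on $B(X_*,2\delta)$. For almost every $X\in B(X_*,\delta)$, monotonicity of the gradient gives $\nabla\varphi_m(X)\cdot(X_j-X)\le C$ for all $j$. Hence $|\nabla\varphi_m(X)|\le C/\delta$, as claimed.

Now $-\partial_y\varphi_m$ is nonincreasing in $y$. So $\sigma_{v_{i,m}}(x)$ stays bounded as $m\to\infty$, for almost every $x$ such that $u_i(x)>0$ and $(x,-2\log u_i(x))\in O$. Since $\mathcal R_m\to0$, Fatou's lemma shows that these $x$ form a null set.

The set $O$ has the form $\{x\in A,\ y>\bar w(x)\}$, where $A$ is open and convex and $\bar w$ is convex. We have shown that $u_i=e^{-\bar w/2}$ almost everywhere on $\{u_i>0\}$. In particular $\bar w$ is finite, hence locally Lipschitz in $A$. Thus $\chi_{\{u_i>0\}}=u_ie^{\bar w/2}$ belongs to $H^1_{\rm loc}(A)$, and so equals 1 in $A$. As $u_i$ vanishes outside $A$, it is log-concave. ∎

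We record what (4.1) says about $\tilde u$. Suppose $u_i\in H^1_0(\Omega_i)$, with $\Omega_i$ bounded and convex. Testing with the distance from $x$ to $s_0\Omega_0+s_1\Omega_1$ shows that
$$
\tilde u\in H^1_0(s_0\Omega_0+s_1\Omega_1). \tag{4.6}
$$
Next test with $\pm y$ and with $e^{(1-r/2)y}$. By (2.1) and Hölder's inequality,
$$
\int\tilde u^2\log\tilde u^2=\sum_is_i\int u_i^2\log u_i^2,\qquad \|\tilde u\|_r\le\|u_0\|_r^{s_0}\|u_1\|_r^{s_1}\quad(0<r\le\infty). \tag{4.7}
$$
Raising the last inequality to the power $r$ and letting $r\to0$ gives
$$
|\{\tilde u>0\}|\le|\{u_0>0\}|^{s_0}\,|\{u_1>0\}|^{s_1}. \tag{4.8}
$$

**4.2 Corollary.** *Let $\Omega$ be bounded and convex, and let $u\in H^1_0(\Omega)$ be admissible. There is a log-concave admissible $\tilde u\in H^1_0(\Omega)$ satisfying (1.1). If $u$ is not log-concave, then $\int|\nabla\tilde u|^2<\int|\nabla u|^2$.*

*Consequently, let $Q$ be positive definite, and let $g$ and $g_\alpha$ be lower semicontinuous convex functions. Suppose that $u$ minimizes*
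$$
\int Q\nabla v\cdot\nabla v+\int g\,d\mu_v,
$$
*with finite energy, among admissible $v\in H^1_0(\Omega)$ subject to any family of constraints $\int g_\alpha\,d\mu_v\le c_\alpha$, and possibly $|\{v>0\}|\le m$. Then $u$ is log-concave.*

**Proof.** Take $u_0=u_1=u$ in Theorem 4.1. By convexity $\bar\pi\preceq\mu_u$, which gives the first part. In the second part, $\tilde u$ satisfies all the constraints. If $u$ were not log-concave, $\mathcal D(u)-\mathcal D(\tilde u)$ would be a nonzero nonnegative matrix, and $\tilde u$ would have smaller energy. ∎

**Remark.** The terms $\int g\,d\mu_v$ are the integrals $\int F(x,v)$ for which $F(x,0)=0$ and $F_s(x,s)/s$ is a convex function of $(x,\log s)$. Examples are $V(x)s^2$ with $V$ convex, $s^r$ for every $r>0$, and $\pm s^2\log s$.

Let $\lambda(\Omega,m)$ be the least first Dirichlet eigenvalue of a subset of $\Omega$ of measure at most $m$. That is, $\lambda(\Omega,m)$ is the minimum of $\int|\nabla v|^2$ over admissible $v\in H^1_0(\Omega)$ with $|\{v>0\}|\le m$.

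**4.3 Corollary.** *For bounded convex $\Omega_0,\Omega_1$ and $m_0,m_1>0$,*
$$
\lambda\big(s_0\Omega_0+s_1\Omega_1,\ m_0^{s_0}m_1^{s_1}\big)\le s_0\lambda(\Omega_0,m_0)+s_1\lambda(\Omega_1,m_1).
$$

**Proof.** Apply Theorem 4.1 to the two minimizers, and use (4.6) and (4.8). ∎

We turn finally to perimeter. The point is that (4.7) controls both the maximum and the entropy, and that $-s^2\log s^2$ is a double well potential on $[0,1]$.

**4.4 Theorem.** *Let $E_0,E_1\subset\mathbb R^n$ be bounded sets of finite perimeter and positive measure. There is a bounded convex set $E$ with*
$$
|E|=|E_0|^{s_0}|E_1|^{s_1},\qquad\frac{P(E)}{|E|}\le s_0\frac{P(E_0)}{|E_0|}+s_1\frac{P(E_1)}{|E_1|},
$$
*such that*
$$
\frac1{|E|}\int_EV\le\frac{s_0}{|E_0|}\int_{E_0}V_0+\frac{s_1}{|E_1|}\int_{E_1}V_1 \tag{4.9}
$$
*whenever $V,V_0,V_1$ are finite convex functions with $V(s_0x_0+s_1x_1)\le s_0V_0(x_0)+s_1V_1(x_1)$ for all $x_0,x_1$. In particular (1.2) holds.*

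**Proof.** Let $B_R$ contain the closures of $E_0$ and $E_1$. For $v\in H^1_0(B_R)$ with $0\le v\le1$ put
$$
\mathcal F_\delta(v)=\int\delta|\nabla v|^2+\delta^{-1}U(v),\qquad U(s)=-s^2\log s^2,
$$
and let $c_0=2\int_0^1\sqrt U$. We use the two parts of the Modica–Mortola theorem [Mo]:

(i) If $\mathcal F_\delta(v_\delta)$ is bounded as $\delta\to0$, then a subsequence of $v_\delta$ converges in $L^1$ to some $\chi_E$, and $c_0P(E)\le\liminf\mathcal F_\delta(v_\delta)$ along it.

(ii) There are $v_{i,\delta}\to\chi_{E_i}$ in $L^1$ with $\mathcal F_\delta(v_{i,\delta})\to c_0P(E_i)$.

Put $a_i=\int v_{i,\delta}^2$ and $a=a_0^{s_0}a_1^{s_1}$. Apply Theorem 4.1 to $u_i=v_{i,\delta}/\sqrt{a_i}$, and let $\tilde v_\delta=\sqrt a\,\tilde u$. By (4.6) and (4.7), $\tilde v_\delta\in H^1_0(B_R)$, $0\le\tilde v_\delta\le1$, and
$$
\frac1a\int U(\tilde v_\delta)=\sum_i\frac{s_i}{a_i}\int U(v_{i,\delta}).
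$$
Together with (4.1), this gives
$$
\frac{\mathcal F_\delta(\tilde v_\delta)}a\le\sum_is_i\frac{\mathcal F_\delta(v_{i,\delta})}{a_i},\qquad \frac1a\int V\tilde v_\delta^2\le\sum_i\frac{s_i}{a_i}\int V_iv_{i,\delta}^2 .
$$
By (i), a subsequence of $\tilde v_\delta$ converges to some $\chi_E$. The functions $\tilde v_\delta$ are log-concave, so $E$ is convex up to a null set. Since $a_i\to|E_i|$, the statements on volume and perimeter, and (4.9), follow in the limit.

If $E_i\subset\Omega_i$, take $V_i$ to be the distance to $\Omega_i$ and $V$ the distance to $s_0\Omega_0+s_1\Omega_1$. Then (4.9) shows that $E\subset s_0\Omega_0+s_1\Omega_1$ up to a null set, and (1.2) follows. ∎

**Remark.** Take $E_0=E_1$. Then every bounded set of finite perimeter can be replaced by one convex set of the same volume which has no more perimeter and no larger integral of any convex function. The replacement lies in every closed convex set that contains the original. Taking instead $\Omega_0=\Omega_1=\Omega$ in (1.2) shows that $I(\Omega,v)/v$ is a convex function of $\log v$.
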